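\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\proof}{\par\medskip\noindent{\bf Proof.\ }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\para}[2]{\par\bigskip\noindent{\it{\bf #1}. #2}}
\newcommand{\topic}[1]{\par\medskip\noindent$\bullet$ \underline{\sl #1}\par}

\title{The Sharp Growth Rate of Sobolev Norms on Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Carrying the geometry of resonances of Guzzo, Chierchia and Benettin over to
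Fourier space, we find the fastest possible growth of the $H^s$ norm for
linear Schr\"odinger equations with a time--dependent potential, on every flat
torus of dimension $d\ge2$. For potentials with $m>1$ derivatives in time and
$\ell\ge 2m$ derivatives in space it is $t^{s(1-p)/(2-p)}$, where
$p=(1-1/m)(1-1/\ell)^{d-1}$. For potentials of Gevrey index $b$ in space and
$a\ge2b$ in time it is $(\log t)^{s(a+(d-1)b)}$.
\end{abstract}

\section{Introduction and results}

\noindent{\it{\bf A}. Motivations.}
In 1999 J.~Bourgain \cite{Bo1} studied the transfer of energy to high
frequencies in the equation
\begin{equation}\label{eq}
i\partial_tu=-\Delta u+V(t,x)u\ ,\qquad (t,x)\in\R\times\T\ ,
\end{equation}
where $\T$ is a torus of dimension $d$ and $V$ is real. The potential need not
be small, nor recurrent in time. The $L^2$ norm is conserved, and the transfer
is measured by the Sobolev norms $\|u(t)\|_s$. On the square torus his result
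reads:

\medskip\noindent
{\it If $V$ is bounded with all its derivatives, then
$\|u(t)\|_s\le C_{s,\epsilon}(1+|t|)^\epsilon\|u(0)\|_s$ for all
$s,\epsilon>0$.}

\medskip\noindent
The norms can be unbounded \cite{Bo2}. At the other end of the regularity
scale, if only $V$ and $\partial_tV$ are bounded, the energy identity gives
$\|u(t)\|_1=O(t^{1/2})$. One is thus led to ask for {\sl the true rate of
growth, as a function of the regularity of $V$ and of the dimension}. This is
the quantum counterpart of the problem of optimal exponents in Nekhoroshev's
theorem \cite{Ne}, and it is the subject of this paper.

\medskip\noindent
We first recall what is known. Bourgain's theorem was proved again by normal
forms in \cite{De}. It was extended to all flat tori in \cite{BM}, to unbounded
perturbations in \cite{BLM}, and to steep integrable quantum systems in
\cite{BL}. The use of Nekhoroshev's geometry of resonances in this problem is
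due to Bambusi, Langella and Montalto \cite{BLM,BL}. All these papers give the
bound $t^\epsilon$ for smooth perturbations.

Logarithmic bounds were obtained in \cite{Bo2} for analytic quasi--periodic
potentials with $d=1$, and with $d=2$ for small potentials. On the circle,
general analytic and Gevrey potentials are treated in \cite{Wa,FZ}. The recent
preprint \cite{WX} deals with Denjoy--Carleman potentials. Power--law bounds
under finite regularity in time are classical when the gaps of the unperturbed
spectrum increase \cite{Nen,MR}, a property which fails on tori with $d\ge2$.
Examples with logarithmic growth are given in \cite{Bo2} and, for $d=2$, in
\cite{Ch}. For the corresponding problem in classical mechanics see \cite{GZ}.
To our knowledge, {\sl for $d\ge2$ matching upper and lower rates were not
known in any H\"older or Gevrey class}.

\medskip\noindent
We obtain such rates whenever one derivative in time is matched by at least two
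derivatives in space. This includes the scaling of the equation itself, which
is the one inherited by a potential built from a solution, such as $V=|v|^2$.

\para{B}{Statement of the results.}
Let $\T$ be any flat torus of dimension $d\ge2$ and let $\Gamma\subset\R^d$ be
its lattice of frequencies. The plane waves $e_\xi=e^{i\xi\cdot x}$,
$\xi\in\Gamma$, are orthonormal for the normalized measure, and for
$u=\sum u_\xi e_\xi$ we set $\|u\|_s^2:=\sum(1+|\xi|)^{2s}|u_\xi|^2$.

We write $V\in\cC^{m,\ell}$ if $V$ is bounded in $C^m(\R)$ as a function of $t$
and in $C^\ell(\R)$ as a function of each $x_i$, uniformly in the remaining
variables.\footnote{If $m=n+\alpha$ with $n$ an integer and $0<\alpha\le1$,
then $C^m(\R)$ consists of the functions whose derivatives of order $\le n$ are
bounded and whose $n$th derivative is uniformly $\alpha$--H\"older. Our examples
also satisfy the corresponding bounds on mixed derivatives.}
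For $a,b\ge1$ we write $V\in\cG^{a,b}$ if, for some $C$ and all $n\ge0$,
\[
\sup|\partial_t^nV|\le C^{n+1}n!^{\,a}\ ,\qquad
\sup|\partial_{x_i}^nV|\le C^{n+1}n!^{\,b}\qquad(1\le i\le d)\ .
\]
Given a class of potentials and a function $\cR(t)$, consider two properties.
\begin{itemize}
\item[(U)] For every real $V$ in the class there is $C$ such that all
solutions with $u(0)\in H^s$ satisfy
\[
\|u(t)\|_s\le C\big(\|u(0)\|_s+\cR(t)^s\|u(0)\|_0\big)\qquad\forall\,t\in\R\ .
\]
\item[(L)] There are a real $C^\infty$ potential in the class and a solution,
with $u(0)$ a plane wave, such that for every $s>0$ and some $c_s>0$
\[
\|u(t)\|_s\ge c_s\,\cR(t)^s\qquad\forall\,t\ge0\ .
\]
\end{itemize}

\begin{theorem}\label{T1}
Let $m>1$, $\ell\ge2m$, and
\[
p:=\Big(1-\frac1m\Big)\Big(1-\frac1\ell\Big)^{d-1}\ ,\qquad
\nu:=\frac{1-p}{2-p}\ .
\]
Then $\cC^{m,\ell}$ satisfies {\rm(U)}, for $0<s<\ell$, and {\rm(L)}, both with
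$\cR(t)=(1+|t|)^\nu$.
\end{theorem}

\begin{theorem}\label{T2}
Let $b\ge1$ and $a\ge2b$. Then $\cG^{a,b}$ satisfies {\rm(U)}, for all $s>0$,
and {\rm(L)}, both with
\[
\cR(t)=\big(\log(2+|t|)\big)^{a+(d-1)b}\ .
\]
Property {\rm(L)} holds with this $\cR$ for all $a\ge b$.
\end{theorem}

\noindent
Outside these ranges we do not determine the exact exponent. In particular, for
potentials analytic in both variables, that is for
$\cG^{1,1}\subset\cG^{2,1}$, Theorem~\ref{T2} gives (L) with exponent $d$ and
(U) with exponent $d+1$, and we leave this gap open. It closes if the
dispersion is slightly weaker, for instance for the capillary dispersion
$|\xi|^{3/2}$.

\begin{theorem}\label{T3}
Replace $-\Delta$ in {\rm(\ref{eq})} by $(-\Delta)^{\mu/2}$, where
$1<\mu\le2-\frac1{d+1}$. Then $\cG^{1,1}$ satisfies {\rm(U)}, for all $s>0$,
and {\rm(L)}, both with $\cR(t)=(\log(2+|t|))^{d/(\mu-1)}$.
\end{theorem}

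\para{C}{Quantitative comments.}
The constant in (U) depends on $V$ only through the bounds which define its
class. No arithmetic condition on $\Gamma$ is needed, and the exponents are the
same on all tori. For $m=2$ and $\ell=4$ one finds $\nu=5/13$ if $d=2$ and
$\nu=23/55$ if $d=3$. For large $m$ and $\ell$,
\[
\nu\sim\frac1m+\frac{d-1}\ell\ ,
\]
which tells how many derivatives a given $\epsilon$ costs in Bourgain's theorem.
For fixed $m,\ell$ and $d\to\infty$, $\nu$ tends to the exponent $1/2$ given by
the energy identity.

\para{D}{On the proof.}
The upper bounds follow the pattern of Nekhoroshev's theorem: a geometric
construction, a normal form and a confinement argument. The exponents are
decided by the geometric construction.

Its key idea comes from the work of Guzzo, Chierchia and Benettin on steep
Hamiltonians \cite{GCB}. P\"oschel \cite{Po} gave the resonant zone of a
lattice $\Lambda$ of dimension $j$ the width $\lambda_j/|\Lambda|$, where
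$|\Lambda|$ is the volume of $\Lambda$ and the $\lambda_j$ form a geometric
progression. In \cite{GCB} the volume weights are kept, while each ratio
$\lambda_{j+1}/\lambda_j$ follows its own power law. There this freedom serves
to accommodate the steepness indices. Our unperturbed energy $|\xi|^2$ is
convex, but finite smoothness turns out to act like steepness, with indices
$m/(m-1)$ and $\ell/(\ell-1)$. This is the origin of the product $p$.

A potential of finite smoothness lets mass leak out of every resonant block, so
we must also measure how much each jump between blocks matters. To this end we
assemble the zones into one function $F$, a maximum of quadratic polynomials
indexed by lattices. It is close to the energy, it does not change under short
resonant jumps, and its variation under the other jumps is bounded
sharply.\footnote{The use of the energy for confinement in convex systems goes
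back to \cite{BG}. Maxima over rational subspaces weighted by volume appear in
homogeneous dynamics, see \cite{EMM}.}

The lower bounds use the same widths. The potential feeds energy into the
first component of $\xi$, and almost elastic jumps pass it from each component
to the next, much larger, one. Each jump is performed by the familiar resonant
``$\pi$--pulse'' of a two--level system.

\para{E}{}
The geometric construction occupies \S\,\ref{S:geo} and the normal form
\S\,\ref{S:nf}. For Theorems~\ref{T1} and~\ref{T2}, (U) is proved in
\S\,\ref{S:up} and (L) in \S\,\ref{S:low}. Theorem~\ref{T3} is proved in
\S\,\ref{S:frac}. Appendix~\ref{A:band} contains operator versions of the
inequalities of Bernstein and Jackson, and Appendix~\ref{A:par} checks the
relations among the parameters. The letters $c,C$ denote positive constants
which do not depend on time or on the scale $\rho$ introduced below.

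\section{Geometry of resonances}\label{S:geo}

\subsection{Auxiliary parameters}

A {\bf scale} is a sequence $\rho=(\rho_1,\dots,\rho_d)$ with $\rho_1\ge1$
whose ratios $K_j:=\rho_j/\rho_{j-1}$ satisfy
\[
1\le K_2\le\dots\le K_d\ .
\]
We also set $K_1:=K_2$. The lemmata of this section hold for every scale, with
constants depending only on $\Gamma$. We shall apply them to two families,
indexed by $\tau\ge1$.

\medskip\noindent
{\sl H\"older case.} Set $a:=1/m$ and $b:=1/\ell$, so that the assumption
$\ell\ge2m$ reads $a\ge2b$, as in Theorem~\ref{T2}. Let
\begin{equation}\label{holder}
L_1:=\tau^{\frac1{1-a}}\ ,\qquad L_{j+1}:=L_j^{\frac1{1-b}}\ ,\qquad
\rho_j:=L_j/\tau\ .
\end{equation}
Then (see Appendix~\ref{A:par}), for $1\le j\le d-1$,
\begin{gather}
\rho_1=L_1^a\ ,\qquad K_{j+1}=L_{j+1}^b\ ,\qquad
\rho_d=(\tau\rho_d^2)^\nu\ ,\label{rel1}\\
\ell\nu\ge1\ ,\qquad K_{j+1}\le\rho_j^{m/(\ell-1)}\ ,\qquad
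m/(\ell-1)<1\ .\label{rel2}
\end{gather}
{\sl Gevrey case.} With $C_0\ge1$ the constant of Lemma~\ref{L:path}, which
depends only on $\Gamma$, let
\begin{equation}\label{gevrey}
\rho_j:=C_0\,\tau^{a+(j-1)b}\ ,\qquad\mbox{so that}\quad K_j=\tau^b\ .
\end{equation}

\subsection{Resonant and non--resonant domains}

A sublattice $\Lambda$ of $\Gamma$ is maximal if it contains all the points of
$\Gamma$ in its real span. Let $\pi_\Lambda$ be the orthogonal projection onto
that span, $\pi_\Lambda^\perp:=1-\pi_\Lambda$, and let $|\Lambda|$ be the
volume of a fundamental cell, with $|\{0\}|:=1$. The exterior powers of
$\Gamma$ are discrete. Hence $|\Lambda|\ge c$ for all $\Lambda$, and only
finitely many maximal lattices have volume below a given bound.

A maximal lattice $\Lambda$ of dimension $j$ is {\bf admissible} if
$\Lambda=\Gamma$, or if $j\le d-1$ and
\[
|\Lambda|\le\rho_{j+1}/\rho_1\ .
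\]
In particular $\{0\}$ is admissible. For admissible lattices we set
\[
\delta_{\{0\}}:=0\ ,\qquad
\delta_\Lambda:=\frac{3^j\rho_j}{|\Lambda|}\quad(j\ge1)\ ,\qquad
\gamma_\Lambda:=\frac{3^j\rho_{j+1}}{|\Lambda|}\quad(j\le d-1)\ ,
\]
so that
\begin{equation}\label{gamma}
\gamma_\Lambda\ge\rho_1\ ,\qquad\gamma_\Lambda\ge K_{j+1}\delta_\Lambda\ .
\end{equation}
The {\bf resonant zone} of $\Lambda$ is the set
$\{|\pi_\Lambda\xi|\le\delta_\Lambda\}$. It is exactly the set where
\[
F_\Lambda(\xi):=|\pi_\Lambda^\perp\xi|^2+\delta_\Lambda^2
=|\xi|^2+\delta_\Lambda^2-|\pi_\Lambda\xi|^2
\]
is at least $|\xi|^2$. Note that $F_\Lambda$ is constant on the planes parallel
to $\Lambda$, which are the fast drift planes of \cite{Ne}. We define the
{\bf modified energy} and the {\bf blocks} by
\[
F(\xi):=\max_{\Lambda\ {\rm admissible}}F_\Lambda(\xi)\ ,\qquad
\cB_\Lambda:=\{\xi\in\Gamma:\ F(\xi)=F_\Lambda(\xi)\}\ .
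\]
The blocks cover $\Gamma$, and $\cB_{\{0\}}$ is the non--resonant one.

\subsection{Geometric properties of the resonant domains}

\topic{Size of the blocks}

\begin{lemma}\label{L:size}
{\rm(i)} One has $0\le F(\xi)-|\xi|^2\le C\rho_d^2$ and
\begin{equation}\label{Fsize}
c\,(|\xi|+\rho_d)^2\le F(\xi)\le C(|\xi|+\rho_d)^2\ .
\end{equation}
{\rm(ii)} If $\xi\in\cB_\Lambda$, then $|\pi_\Lambda\xi|\le\delta_\Lambda$ and,
for every admissible $\Lambda_+$,
\begin{equation}\label{next}
|\pi_{\Lambda_+}\xi|^2-|\pi_\Lambda\xi|^2\ge
\delta_{\Lambda_+}^2-\delta_\Lambda^2\ .
\end{equation}
\end{lemma}

\proof For (i), observe that $F_{\{0\}}=|\xi|^2$, that
$F_\Gamma=(3^d\rho_d/|\Gamma|)^2$, and that $\delta_\Lambda\le C\rho_d$ for all
$\Lambda$. The two claims in (ii) are the inequalities
$F_\Lambda(\xi)\ge F_{\{0\}}(\xi)$ and $F_\Lambda(\xi)\ge F_{\Lambda_+}(\xi)$.
\qed

\topic{Small divisors}

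\medskip\noindent
The next proof adapts those of \cite[Lemma 2.2]{GCB} and of the Geometric Lemma
of \cite{Po}. Here the cut--off $K_{j+1}$ depends on the dimension of the
resonance.

\begin{lemma}\label{L:div}
Let $\xi\in\cB_\Lambda$, with $\dim\Lambda=j\le d-1$. If
$k\in\Gamma\setminus\Lambda$ and $|k|\le K_{j+1}$, then
$|k\cdot\xi|\ge\gamma_\Lambda$.
\end{lemma}

\proof Let $\Lambda_+$ be the maximal lattice of dimension $j+1$ containing
$\Lambda$ and $k$, and let $k':=\pi_\Lambda^\perp k$. The lattice generated by
$\Lambda$ and $k$ has volume $|\Lambda||k'|$ and lies in $\Lambda_+$, so
\begin{equation}\label{vol}
|\Lambda_+|/|\Lambda|\le|k'|\le K_{j+1}\ .
\end{equation}
The lattice $\Lambda_+$ is admissible: either it is $\Gamma$, or
$|\Lambda_+|\le K_{j+2}\,\rho_{j+1}/\rho_1=\rho_{j+2}/\rho_1$.
Now $\pi_{\Lambda_+}-\pi_\Lambda$ is the orthogonal projection onto $\R k'$,
and $\delta_{\Lambda_+}|\Lambda_+|/|\Lambda|=3\gamma_\Lambda$. By (\ref{vol}),
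(\ref{next}) and (\ref{gamma}),
\begin{align*}
(k'\cdot\xi)^2&=|k'|^2\big(|\pi_{\Lambda_+}\xi|^2-|\pi_\Lambda\xi|^2\big)
\ge\frac{|\Lambda_+|^2}{|\Lambda|^2}
\big(\delta_{\Lambda_+}^2-\delta_\Lambda^2\big)\\
&\ge9\gamma_\Lambda^2-K_{j+1}^2\delta_\Lambda^2\ge8\gamma_\Lambda^2\ .
\end{align*}
On the other hand
$|\pi_\Lambda k\cdot\xi|\le K_{j+1}\delta_\Lambda\le\gamma_\Lambda$. Hence
$|k\cdot\xi|\ge(\sqrt8-1)\gamma_\Lambda$.
\qed

\topic{Jumps between blocks}

\medskip\noindent
A pair $\xi,\xi'\in\Gamma$ is an {\bf $(E,K)$--step} if
$\big||\xi'|^2-|\xi|^2\big|\le E$ and $|\xi'-\xi|\le K$. The following estimate
takes the place of the non--overlapping lemma of \cite{GCB}.

\begin{lemma}\label{L:step}
Let $1\le K^2\le E$. Every $(E,K)$--step satisfies
$|F(\xi')-F(\xi)|\le C\,\Omega(E,K)$, where
\[
\Omega(E,K):=E\,{\bf1}_{\{E\ge\rho_1\}}
+\sum_{j=1}^{d-1}\rho_jK\,{\bf1}_{\{K\ge K_{j+1}\}}\ .
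\]
\end{lemma}

\proof By symmetry it suffices to bound $F(\xi)-F(\xi')$ from above. Let
$\xi\in\cB_\Lambda$, $j:=\dim\Lambda$ and $k:=\xi'-\xi$. Then
$F(\xi)-F(\xi')\le F_\Lambda(\xi)-F_\Lambda(\xi')$, and the right side vanishes
if $k\in\Lambda$. Assume $k\notin\Lambda$, so that $j\le d-1$. By
Lemma~\ref{L:size}--(ii),
\begin{equation}\label{incr}
F_\Lambda(\xi)-F_\Lambda(\xi')=|\xi|^2-|\xi'|^2
+2k\cdot\pi_\Lambda\xi+|\pi_\Lambda k|^2\le2E+2|k|\delta_\Lambda\ .
\end{equation}
There are two cases.

\smallskip\noindent
(a) $|k|\le K_{j+1}$. Since $2|k\cdot\xi|\le E+|k|^2\le2E$, Lemma~\ref{L:div}
gives $E\ge\gamma_\Lambda$. By (\ref{gamma}) we get $E\ge\rho_1$ and
$|k|\delta_\Lambda\le E$. Thus (\ref{incr}) is at most $4E\le4\Omega$.

\smallskip\noindent
(b) $|k|>K_{j+1}$. Then $K\ge K_{j+1}\ge K_2$. The term $|k|\delta_\Lambda$ is
zero if $j=0$, and is at most $C\rho_jK\le C\Omega$ otherwise. Moreover either
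$E\ge\rho_1$ or $E\le\rho_1K$, and in both cases $E\le\Omega$.
\qed

\noindent
As a by--product we get an explicit form of the clustering property on which
\cite{Bo1,De,BM} are based.

\begin{corollary}\label{C:chain}
Let $1\le K^2\le E$. If $\xi$ and $\xi'$ are joined by a chain of
$(E,K)$--steps, then $\big||\xi'|^2-|\xi|^2\big|\le C(EK^{d-1})^2$.
\end{corollary}

\proof Take the scale with $\rho_1=2E$ and all $K_j=2K$. Then $\Omega(E,K)=0$,
so $F(\xi)=F(\xi')$. Apply Lemma~\ref{L:size}--(i).
\qed

\section{Normal form and dynamics in Fourier space}\label{S:nf}

The normal form turns regularity in time into decay with respect to energy
differences, as in \cite{De}. We remove only the terms which oscillate faster
than a large fixed frequency, so the construction converges.

In this section $D:=-i\nabla$ and $H:=\omega(D)$, where $\omega(\xi)=|\xi|^2$
or $\omega(\xi)=|\xi|^\mu$. The entries of an operator $A$ on $L^2$ are
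$A_{\xi\xi'}:=\langle Ae_{\xi'},e_\xi\rangle$, and $\|A\|$ is its norm. To a
family $A(t)$ of bounded operators we associate
\[
A(t,y):=e^{iy\cdot D}A(t)e^{-iy\cdot D}\ ,\qquad y\in\R^d\ .
\]
Let $\cA$ be the space of families for which this operator--valued function
has the regularity assumed for $V$. In the H\"older case $\|A\|_\cA$ is the sum
of the $C^m$ norm in $t$ and of the $C^\ell$ norms in the $y_i$, each taken
uniformly in the other variables. In the Gevrey case
\[
\|A\|_\cA:=\sum_{n\ge0}r^n\Big(\frac{\sup\|\partial_t^nA\|}{n!^{\,a}}
+\sum_{i=1}^d\frac{\sup\|\partial_{y_i}^nA\|}{n!^{\,b}}\Big)\ ,
\]
with $r>0$ small. By Leibniz' rule $\cA$ is a Banach algebra, in the sense that
$\|AB\|_\cA\le C\|A\|_\cA\|B\|_\cA$. It contains the multiplication by $V$, for
which $A(t,y)$ is the multiplication by $V(t,\cdot+y)$.

Below, $L$ runs over $1,2,4,\dots$, and
\[
\varepsilon_L:=L^{-1}\quad\mbox{(H\"older case)}\ ,\qquad
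\varepsilon_L:=e^{-cL}\quad\mbox{(Gevrey case)}\ .
\]
We fix $s>0$, with $s<\ell$ in the H\"older case. By Lemma~\ref{L:jack}, the
elements of $\cA$ are bounded on $H^s$, uniformly in $t$.

\begin{lemma}\label{L:nf}
There are $\lambda>0$ and $W,Z\in\cA$, with $W^{-1}\in\cA$, such that:

\noindent
{\rm(i)} $u=W(t)v$ solves $i\partial_tu=(H+V)u$ if and only if
$i\partial_tv=(H+Z)v$;

\noindent
{\rm(ii)} $Z=\sum_LZ_L$, where $\sup_t\|Z_L(t)\|\le C\varepsilon_L$ and
$(Z_L)_{\xi\xi'}=0$ unless
\[
|\xi-\xi'|\le L^b\ ,\qquad|\omega(\xi)-\omega(\xi')|\le(1+\lambda)L^a\ .
\]
\end{lemma}

\proof Let $\chi_\lambda,\psi_\lambda$ be the kernels of
Appendix~\ref{A:band}. Define, by a strong integral,
\[
(PA)(t):=\int\chi_\lambda(\sigma)\,e^{-i\sigma H}A(t-\sigma)e^{i\sigma H}
\,d\sigma\ ,
\]
and define $QA$ in the same way with $\psi_\lambda$. Since $H$ commutes with
$D$, we have $\|PA\|_\cA\le C\|A\|_\cA$ and
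$\|QA\|_\cA\le C\lambda^{-1}\|A\|_\cA$, with $C$ independent of $\lambda$.
Therefore, if $\lambda$ is large, the equation
\begin{equation}\label{fix}
B=V-iV\,(QB)+i\,(QB)(PB)
\end{equation}
is solved by contraction in the ball $\|B\|_\cA\le2\|V\|_\cA$. Set
\[
W:=1-iQB\ ,\qquad Z:=PB\ .
\]
For large $\lambda$, which we now fix, $W$ is invertible in $\cA$.

Write $\tilde A(t):=e^{itH}A(t)e^{-itH}$. Then
$\widetilde{PB}=\chi_\lambda*\tilde B$ and
$\widetilde{QB}=\psi_\lambda*\tilde B$. By (\ref{kernel}), $\tilde W$ is
strongly $C^1$, and by (\ref{fix})
\[
i\partial_t\tilde W=\tilde B-\tilde Z=\tilde V\tilde W-\tilde W\tilde Z\ .
\]
This is (i), written for $e^{itH}u$ and $e^{itH}v$.

For (ii), decompose $B=\sum B_L$ by Lemma~\ref{L:jack} and set $Z_L:=PB_L$. The
entry $(Z_L)_{\xi\xi'}$ is the convolution in time of $(B_L)_{\xi\xi'}$ with
$\chi_\lambda(\sigma)e^{-i\sigma(\omega(\xi)-\omega(\xi'))}$. The first factor
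is zero if $|\xi-\xi'|>L^b$. The Fourier transforms of the two factors have
disjoint supports if $|\omega(\xi)-\omega(\xi')|>L^a+\lambda$.
\qed

\section{The confinement argument and the upper bounds}\label{S:up}

We prove (U) in Theorems~\ref{T1} and~\ref{T2}. Fix $T\ge2$. In the H\"older
case take the scale (\ref{holder}) with $\tau\rho_d^2=T$. In the Gevrey case
take the scale (\ref{gevrey}) with $\tau=M\log T$, where $M$ is a large
constant. In both cases $R:=\rho_d\le C\,\cR(T)$. Let
\[
\phi:=\frac s2\log F(D)\ ,\qquad\cE:=e^\phi Ze^{-\phi}-Z\ .
\]
We claim that
\begin{equation}\label{claim}
\sup_t\|\cE(t)\|\le C/T\ .
\end{equation}

The non--zero entries of $Z_L$ are $(E,K)$--steps with $E=(1+\lambda)L^a$ and
$K=L^b$. Since $a\ge2b$, we have $K^2\le E$. Let $\Omega_L:=\Omega(E,K)$, and
let $\kappa_L$ be the supremum of $F(\xi')/F(\xi)$ over these steps. By
(\ref{Fsize}) and Lemma~\ref{L:step},
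\[
\kappa_L\le C(1+L^b/R)^2\ ,\qquad\kappa_L\le1+C\,\Omega_L/R^2\ .
\]
By Lemma~\ref{L:bern},
$\|e^\phi Z_Le^{-\phi}-Z_L\|\le(\kappa_L^{s/2}-1)\|Z_L\|$. If $L^b\le R$ then
$\kappa_L\le C$, so that $\kappa_L^{s/2}-1\le C(\kappa_L-1)$. Hence
\begin{equation}\label{sums}
\|\cE\|\le\frac C{R^2}\sum_L\varepsilon_L\Omega_L
+C\sum_{L^b>R}\varepsilon_L\Big(\frac{L^b}R\Big)^s\ .
\end{equation}

\noindent
{\sl H\"older case.} By (\ref{rel1}), the conditions $E\ge\rho_1$ and
$K\ge K_{j+1}$ imply $L\ge cL_1$ and $L\ge L_{j+1}$, respectively. Summing
geometric series,
\[
\sum_L\frac{\Omega_L}L\le
C\Big(L_1^{a-1}+\sum_{j=1}^{d-1}\rho_jL_{j+1}^{b-1}\Big)=\frac{Cd}\tau\ ,
\]
because by (\ref{holder}) each of the $d$ terms equals $1/\tau$. So the first
term in (\ref{sums}) is at most $C/(\tau R^2)=C/T$. Since $s<\ell$, the second
is at most $CR^{-\ell}=CT^{-\ell\nu}$, and $\ell\nu\ge1$ by (\ref{rel2}).

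\smallskip\noindent
{\sl Gevrey case.} Both sums involve only $L\ge c\tau$, and
$\Omega_L\le CRL^a$. So (\ref{sums}) is at most $Ce^{-c\tau}$, with constants
independent of $M$. This is at most $C/T$ if $M$ is large, and (\ref{claim}) is
proved.

\medskip
Now let $u=Wv$ be a solution in $H^s$ and let $z:=e^\phi v$. Then
\[
i\partial_tz=(H+Z)z+\cE z\ .
\]
The propagator of $H+V$ is unitary. By Lemma~\ref{L:nf}--(i), that of $H+Z$ is
bounded on $L^2$, uniformly in the initial and final times. Duhamel's formula,
Gronwall's lemma and (\ref{claim}) give $\|z(t)\|_0\le C\|z(0)\|_0$ for
$|t|\le T$. By (\ref{Fsize}), and since $W^{\pm1}$ are bounded on $L^2$ and on
$H^s$, the norm $\|z\|_0$ is comparable to $\|u\|_s+R^s\|u\|_0$. Taking
$T=2+|t|$ we obtain (U).
\qed

\section{Escape from the resonances and the lower bounds}\label{S:low}

\subsection{A path in Fourier space}

Fix a basis $g_1,\dots,g_d$ of $\Gamma$, and use orthonormal coordinates in
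which $g_j=(*,\dots,*,h_j,0,\dots,0)$, with $h_j>0$ in the $j$th place.

\begin{lemma}\label{L:path}
There is $C_0\ge1$ with the following property. Let $\rho$ be a scale with
\begin{equation}\label{adm}
C_0\le K_{j+1}\le\rho_j/C_0\qquad(1\le j\le d-1)\ .
\end{equation}
Then every point of $\Gamma$ in the box $\prod[\rho_j,3\rho_j]$ is joined to a
point of $\prod[2\rho_j,3\rho_j]$ by a finite sequence of moves $\xi\to\xi'$
between lattice points of the first box. Each move has a type
$j\in\{1,\dots,d\}$, and:

\noindent
{\rm(i)} all moves satisfy $\big||\xi'|^2-|\xi|^2\big|\le C\rho_1$;

\noindent
{\rm(ii)} $0<|\xi'-\xi|\le C$ for type $1$, and $0<|\xi'-\xi|\le CK_j$ for type
$j\ge2$;

\noindent
{\rm(iii)} there are at most $C\rho_d^2/\rho_j$ moves of type $j$.
\end{lemma}

\proof Let $\xi$ be the current point and $j$ the least index with
$\xi_j<2\rho_j$. If there is none, we stop. Otherwise we make the move of
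type $j$
\[
\xi':=\xi+g_j+\sum_{i<j}n_ig_i\ ,
\]
with integers $n_i$ to be chosen. The coordinates of index larger than $j$ do
not change, and $\xi_j'=\xi_j+h_j\le3\rho_j$ if $C_0$ is large. Let
$S_i:=\sum_{l\ge i}(\xi_l'^2-\xi_l^2)$. We shall arrange that
\begin{equation}\label{S}
h_i\rho_i\le S_i\le7h_i\rho_i\quad(i\le j)\ ,\qquad
\rho_i\le\xi_i'\le\xi_i\quad(i<j)\ .
\end{equation}
For $i=j$ this holds because $S_j=2h_j\xi_j+h_j^2$.

Let $i<j$ and suppose that $n_{j-1},\dots,n_{i+1}$ have been chosen. As $n_i$
varies, $S_{i+1}$ is fixed and $\xi_i'$ runs over a progression of step $h_i$.
We have $S_i=f(\xi_i')$, where $f(z):=S_{i+1}+z^2-\xi_i^2$. On
$[\rho_i,\xi_i]$ the function $f$ is increasing, with slope at most $6\rho_i$.
Since $\xi_i\ge2\rho_i$, (\ref{adm}) gives, for large $C_0$,
\[
f(\rho_i)\le7h_{i+1}\rho_{i+1}-3\rho_i^2<0\ ,\qquad
f(\xi_i)\ge h_{i+1}\rho_{i+1}>7h_i\rho_i\ .
\]
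Thus the points of $[\rho_i,\xi_i]$ where $h_i\rho_i\le f\le7h_i\rho_i$ form a
closed interval of length at least $h_i$. It meets the progression, and this
fixes $n_i$.

Property (i) is (\ref{S}) for $i=1$. For $i<j$ we have
\begin{equation}\label{loss}
0\le\xi_i^2-\xi_i'^2=S_{i+1}-S_i\le C\rho_{i+1}\ ,
\end{equation}
so $|\xi_i'-\xi_i|\le CK_{i+1}\le CK_j$. This gives (ii).

Finally, let $N_j$ be the number of moves of type $j$ made up to any given
moment. The quantity $\xi_j^2$ stays below $9\rho_j^2$. It is not changed by
moves of lower type, it gains at least $2h_j\rho_j$ in a move of type $j$, and
by (\ref{loss}) it loses at most $C\rho_{j+1}$ in a move of higher type. Hence
$\rho_dN_d\le C\rho_d^2$ and
\[
\rho_jN_j\le C\rho_j^2+C\sum_{l>j}\rho_lN_l\qquad(j<d)\ .
\]
Downward induction gives (iii), and shows that the procedure stops.
\qed

\subsection{Transfer between two modes}

Fix a real $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$. For a move
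$\xi\to\xi'$ let $k:=\xi'-\xi\ne0$ and $E:=|\xi'|^2-|\xi|^2$. A {\bf pulse} of
duration $\theta$ is the potential
\begin{equation}\label{pulse}
g(t)\cos(k\cdot x-Et)\ ,\qquad
g(t):=\frac\beta\theta\,\varphi\Big(\frac t\theta\Big)\ ,\qquad
\beta\in[3,4]\ .
\end{equation}
We shall use very many pulses, so each must be accurate to high order. This
follows from the classical adiabatic expansion (compare \cite{ASY}).

\begin{lemma}\label{L:pulse}
For every integer $N\ge1$ there are $C$ and $\theta_0$, independent of the
move, such that the following holds for $\theta\ge\theta_0$ and a suitable
$\beta$. The solution of {\rm(\ref{eq})} with potential {\rm(\ref{pulse})} and
$u(0)=e_\xi$ stays within $L^2$ distance $C/\theta$ of
${\rm span}(e_\xi,e_{\xi'})$, and
$\|u(\theta)-e^{i\alpha}e_{\xi'}\|_0\le C\theta^{-N}$ for some $\alpha\in\R$.
\end{lemma}

\proof Let $\bar\xi:=\xi+k/2$, so that $E=2k\cdot\bar\xi$, and write
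\[
u=e^{i(\bar\xi\cdot x-|\bar\xi|^2t)}\,w(t',y)\ ,\qquad
t':=|k|^2t\ ,\quad y:=k\cdot x-Et\ ,
\]
with $w(t',y+2\pi)=-w(t',y)$. This preserves normalized $L^2$ norms, and
$e_\xi,e_{\xi'}$ correspond, up to phases, to $e^{-iy/2},e^{iy/2}$. With
$\eta:=(\theta|k|^2)^{-1}\le C/\theta$ the equation becomes
\[
i\partial_{t'}w=-\partial_y^2w+\eta\beta\varphi(\eta t')\cos y\;w\ ,\qquad
0\le t'\le1/\eta\ .
\]
It preserves parity in $y$. On even and on odd antiperiodic functions, $1/4$ is
a simple eigenvalue of $-\partial_y^2$, with eigenfunctions
$f_+:=\sqrt2\cos(y/2)$ and $f_-:=\sqrt2\sin(y/2)$.

For each sign set $\sigma:=\eta t'$ and consider
\begin{equation}\label{wkb}
\exp\Big(-\frac{it'}4-i\int_0^\sigma\zeta\Big)
\sum_{n=0}^N\eta^nw_n(\sigma,y)\ ,\qquad
\zeta:=\sum_{n=0}^{N-1}\eta^n\zeta_n(\sigma)\ ,
\end{equation}
where $w_0:=f_\pm$ and
\[
\Big(-\partial_y^2-\frac14\Big)w_{n+1}
=i\partial_\sigma w_n-\beta\varphi\cos y\;w_n+\sum_{l=0}^n\zeta_lw_{n-l}\ .
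\]
Here $\zeta_n$ is the number which makes the right side orthogonal to $f_\pm$,
and $w_{n+1}$ is the solution of the same parity orthogonal to $f_\pm$. In
particular $\zeta_0=\pm\beta\varphi/2$. All these functions are polynomial in
$\beta$, each $w_n$ has finitely many harmonics in $y$, and $w_n$ vanishes near
$\sigma=0$ and $\sigma=1$ for $n\ge1$.

The function (\ref{wkb}) solves the equation up to $O(\eta^{N+1})$. So it is
within $O(\eta^N)$ of the solution issued from $f_\pm$. Since
$e^{\mp iy/2}=(f_+\mp if_-)/\sqrt2$, this gives the first assertion.
Conservation of the norm forces ${\rm Im}\int_0^1\zeta=O(\eta^N)$. Hence, at
$t'=1/\eta$ and up to a common phase, $f_\pm$ has become
\[
e^{-i\Theta_\pm}f_\pm+O(\eta^N)\ ,\qquad
\Theta_\pm:={\rm Re}\int_0^1\zeta=\pm\frac\beta2+O(\eta)\ .
\]
For small $\eta$, continuity gives $\beta\in[3,4]$ with
$\Theta_+-\Theta_-=\pi$. For this $\beta$, $f_+-if_-$ is sent to $f_++if_-$, up
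to a phase and an error $O(\eta^N)$.
\qed

\subsection{Conclusion of the proof of Theorems~\ref{T1} and~\ref{T2}}
\label{S:end}

{\bf Step 1: the path.} We work in stages $n=n_0,n_0+1,\dots$, with $n_0$
large. At stage $n$ we use the scale (\ref{holder}) with $\rho_d=2^n$, or the
scale (\ref{gevrey}) with $\tau=n$. Condition (\ref{adm}) holds by (\ref{rel1})
and (\ref{rel2}) in the first case, and because $a\ge b$ in the second. From
one stage to the next each $\rho_j$ is multiplied by a factor in $[1,2]$. So
the final box of a stage lies in the initial box of the next one.

Starting from any lattice point $\xi^0$ of the first box, Lemma~\ref{L:path}
yields an infinite path. At each stage it makes at most $C\rho_d^2$ moves and
satisfies $|\xi|\ge\rho_d$.

\medskip\noindent
{\bf Step 2: the solution.} To a move of type $j$ at stage $n$ we assign the
pulse of Lemma~\ref{L:pulse} with
\[
\theta:=L_j=\tau\rho_j\quad\mbox{(H\"older case)}\ ,\qquad
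\theta:=e^n\quad\mbox{(Gevrey case)}\ .
\]
We translate the pulses in time so that they follow one another from $t=0$ on,
and call their sum $V$. Let $u(0):=e_{\xi^0}$.

In the H\"older case $\theta\ge\tau\ge2^{cn}$. So in both cases, if $N$ is
large, the sum of $\theta^{-N}$ over all pulses tends to zero as
$n_0\to\infty$. By unitarity the errors of successive pulses add up. Thus, for
large $n_0$, $u(t)$ is always within $1/4$ of the span of the two modes of the
current move. Since $\|u(t)\|_0=1$, during stage $n$ we have
\begin{equation}\label{low}
\|u(t)\|_s\ge\tfrac12\,\rho_d^s\ .
\end{equation}
In the H\"older case, by Lemma~\ref{L:path}--(iii) and (\ref{rel1}), stage $n$
lasts at most
\[
C\sum_j\frac{\rho_d^2}{\rho_j}\,\tau\rho_j\le C\tau\rho_d^2=C\,2^{n/\nu}\ ,
\]
and so it ends before time $C2^{n/\nu}$. In the Gevrey case it ends before time
$Ce^{2n}$. In both cases $\rho_d\ge c\,\cR(t)$ during the stage, and
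(\ref{low}) is the inequality in (L).

\medskip\noindent
{\bf Step 3: regularity of the potential.} In the H\"older case,
Lemma~\ref{L:path} and (\ref{rel1}) give $|E|\le C\theta^a$ and
$|k|\le C\theta^b$. Hence on each pulse
\[
|\partial_t^q\partial_x^\alpha V|\le C_{q,\alpha}\,
\theta^{-1+q/m+|\alpha|/\ell}\ .
\]
By interpolation between consecutive derivatives, the pulses are uniformly
bounded in $\cC^{m,\ell}$. Their supports in time are disjoint, so
$V\in\cC^{m,\ell}$.

In the Gevrey case we replace each envelope $g$ by $g*G$, where $G$ is the
standard Gaussian density. We have
$\|g*G-g\|_{L^1}\le C\|g'\|_{L^1}\le C/\theta$. By Duhamel's formula the
solution changes in $L^2$ by at most $C\sum\theta^{-1}$, which is less than
$1/4$ for large $n_0$. So (\ref{low}) still holds. At stage $n$ we have
$|E|\le Cn^a$, $|k|\le Cn^b$ and $|g|\le Ce^{-n}$. The original envelopes have
disjoint supports, and $\|G^{(l)}\|_{L^1}\le\sqrt{l!}$. Therefore the new
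potential satisfies
\begin{align*}
|\partial_t^q\partial_x^\alpha V|
&\le C\sum_{l=0}^q\binom ql\sqrt{l!}\;
\sup_n\,e^{-n}(Cn^a)^{q-l}(Cn^b)^{|\alpha|}\\
&\le C^{q+|\alpha|+1}\,q!^{\,a}\,|\alpha|!^{\,b}\ ,
\end{align*}
and belongs to $\cG^{a,b}$.
\qed

\section{Fractional dispersion: proof of Theorem~\ref{T3}}\label{S:frac}

Here $\omega(\xi)=|\xi|^\mu$ and $a=b=1$. Set $\nu_*:=d/(\mu-1)$. The
assumption on $\mu$ means that $\nu_*(2-\mu)=\nu_*-d\ge1$.

\medskip\noindent
{\sl Upper bound.} Given $T\ge2$, let $K:=M\log T$ and $R:=M'K^{\nu_*}$, with
large constants $M,M'$. Call two points of $\Gamma$ equivalent if they are
joined by a chain whose links satisfy $|\xi-\xi'|\le K$ and
$|\omega(\xi)-\omega(\xi')|\le K$.

If $R'\ge R$, a chain starting in $\{|\xi|\le R'\}$ cannot leave
$\{|\xi|\le2R'\}$. Indeed, up to and including its first exit it lies in
$\{|\xi|\le3R'\}$. So its links are $(E,K)$--steps with
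$E=CK(R')^{2-\mu}\ge K^2$. Corollary~\ref{C:chain} would give
$R'\le CK^d(R')^{2-\mu}$, which is false for large $M'$.

Let $r(\xi)$ be the least norm of a point equivalent to $\xi$. By what we have
just shown, $\max(R,r(\xi))$ is comparable to $R+|\xi|$. Let
$\phi:=s\log\max(R,r(D))$. It commutes with $Z_L$ if $(1+\lambda)L\le K$. For
the other $L$, Lemma~\ref{L:bern} gives
$\|e^\phi Z_Le^{-\phi}-Z_L\|\le CL^se^{-cL}$. Thus (\ref{claim}) holds for large
$M$, and (U) follows as at the end of \S\,\ref{S:up}.

\medskip\noindent
{\sl Lower bound.} At stage $n$ use the scale $\rho_j:=C_0n^{\nu_*-d+j}$, which
has $K_j=n$ and satisfies (\ref{adm}). The moves of Lemma~\ref{L:path} have
$|k|\le Cn$, and $E:=\omega(\xi')-\omega(\xi)$ satisfies
$|E|\le C\rho_1\rho_d^{\mu-2}\le Cn$. Use the pulse (\ref{pulse}) with this
$E$, with $\beta=\pi$ and with $\theta=e^n$.

Let $\vartheta(t):=\frac12\int_0^tg$, which goes from $0$ to $\pi/2$. The
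function
\[
\cos\vartheta\;e^{-i\omega(\xi)t}e_\xi
-i\sin\vartheta\;e^{-i\omega(\xi')t}e_{\xi'}
\]
solves the equation up to the two terms
\[
\frac g2\cos\vartheta\;e^{-i(\omega(\xi)-E)t}e_{\xi-k}\ ,\qquad
-\frac{ig}2\sin\vartheta\;e^{-i(\omega(\xi')+E)t}e_{\xi'+k}\ .
\]
The associated divisors, $\omega(\xi-k)-\omega(\xi)+E$ and
$\omega(\xi'+k)-\omega(\xi')-E$, are second differences of $\omega$. The
Hessian of $\omega$ is at least $\mu(\mu-1)|\xi|^{\mu-2}$, so they are at least
$c/\rho_d$. Subtract from the above function the two terms, each divided by its
divisor. This correction is $O(\rho_d/\theta)$ and leaves an error
$O(\rho_d/\theta^2)$ in the equation.

Hence both conclusions of Lemma~\ref{L:pulse} hold with error $C\rho_de^{-n}$.
Since $\sum_n\rho_d^3e^{-n}<\infty$, the argument of \S\,\ref{S:end} for the
Gevrey case applies, and gives (L) with exponent $\nu_*$.
\qed

\appendix
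\small

\section{Band--limited operators}\label{A:band}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{lemma}\label{L:bern}
Let $\phi$ be a real Fourier multiplier and $A$ a bounded operator such that
$A_{\xi\xi'}=0$ whenever $|\phi(\xi)-\phi(\xi')|>\varrho$. Then
$\|e^\phi Ae^{-\phi}-A\|\le(e^\varrho-1)\|A\|$.
\end{lemma}

\proof Let $u,v$ be trigonometric polynomials of norm one. The function
$f(z):=\langle e^{iz\phi}Ae^{-iz\phi}u,v\rangle$ is a finite exponential sum
with frequencies in $[-\varrho,\varrho]$, and $|f|\le\|A\|$ on $\R$.
Bernstein's inequality gives $|f^{(n)}(0)|\le\varrho^n\|A\|$. Sum the Taylor
series of $f(-i)-f(0)$.
\qed

Fix a Schwartz function $\chi$ on $\R$ with $\int\chi=1$ and Fourier transform
supported in $(-1,1)$. Set
\[
\psi(\sigma):={\bf1}_{\{\sigma>0\}}-\int_{-\infty}^\sigma\chi\ ,\qquad
\chi_\lambda(\sigma):=\lambda\chi(\lambda\sigma)\ ,\qquad
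\psi_\lambda(\sigma):=\psi(\lambda\sigma)\ .
\]
For bounded continuous $f$ with values in a Banach space,
\begin{equation}\label{kernel}
(\psi_\lambda*f)'=f-\chi_\lambda*f\ ,\qquad
\|\chi_\lambda\|_{L^1}\le C\ ,\qquad\|\psi_\lambda\|_{L^1}\le C/\lambda\ .
\end{equation}
If $f$ is $\alpha$--H\"older with constant $[f]_\alpha$, $0<\alpha\le1$, then
\begin{equation}\label{kernel2}
\sup\|f-\chi_\lambda*f\|\le C\lambda^{-\alpha}[f]_\alpha\ .
\end{equation}

\begin{lemma}\label{L:jack}
Every $A\in\cA$ is a sum $\sum_LA_L$ of norm--continuous families with
$\sup_t\|A_L\|\le C\varepsilon_L\|A\|_\cA$. The entries $(A_L)_{\xi\xi'}(t)$
vanish for $|\xi-\xi'|>L^b$, and their Fourier transforms in $t$ are supported
in $[-L^a,L^a]$. Moreover $A(t)$ is uniformly bounded on $H^s$, for $s$ as in
{\rm\S\,\ref{S:nf}}.
\end{lemma}

\proof Let $M_0$ be the convolution of $A(t,y)$ in $t$ with $\chi_{L^a}$, and
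$M_i$ its convolution in $y_i$ with $\chi_{L^b/d}$. For an integer $n\ge0$ set
\[
A^{(L)}:=\prod_{i=0}^d\big(1-(1-M_i)^n\big)A\ ,
\]
evaluated at $y=0$. The $i$th factor is a multiple of $M_i$, and
$A_{\xi\xi'}(t,y)=e^{iy\cdot(\xi-\xi')}A_{\xi\xi'}(t)$. So $A^{(L)}$ has the two
support properties. Each factor has norm at most $C^n$ for the supremum norm,
whence
\[
\sup\|A-A^{(L)}\|\le C^n\sum_{i=0}^d\sup\|(1-M_i)^nA\|\ .
\]
By (\ref{kernel}), each factor $1-M_0$ can be traded for one derivative in $t$
and a factor $CL^{-a}$. Likewise $1-M_i$ can be traded for one derivative in
$y_i$ and a factor $CL^{-b}$.

In the H\"older case fix $n\ge\ell+1$ and use (\ref{kernel2}) on the highest
derivative. Since $am=b\ell=1$, the right side is at most $CL^{-1}\|A\|_\cA$.
In the Gevrey case, for $n\le L$, it is at most $C(C_1n/L)^n\|A\|_\cA$ with
some $C_1\ge1$, and we take $n=\lfloor L/(eC_1)\rfloor$. In both cases set
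$A_1:=A^{(1)}$ and $A_L:=A^{(L)}-A^{(L/2)}$.

Finally, Lemma~\ref{L:bern} with $\phi=s\log(1+|D|)$ bounds the norm of $A_L$
on $H^s$ by $(1+L^b)^s\|A_L\|$, which is summable.
\qed

\section{Parameter relations}\label{A:par}

{\bf(\ref{rel1}):} By (\ref{holder}), $\tau=L_1^{1-a}$ and
$L_j=L_{j+1}^{1-b}$. Hence $\rho_1=L_1^a$ and
$K_{j+1}=L_{j+1}/L_j=L_{j+1}^b$. The $L_j$ are non--decreasing, so $\rho$ is a
scale. Moreover $L_d=\tau^{1/p}$, so that $\rho_d=\tau^{(1-p)/p}$ and
$\tau\rho_d^2=\tau^{(2-p)/p}$.

\medskip\noindent
{\bf(\ref{rel2}):} We have $\ell\ge2m>m+1$, which gives the last inequality.
Since $1-p\ge1/m$, we get $\nu\ge1/(m+1)\ge1/\ell$. Finally
$\tau=\rho_1^{m-1}$, so $L_j=\tau\rho_j\le\rho_j^m$ and
$K_{j+1}=L_j^{1/(\ell-1)}\le\rho_j^{m/(\ell-1)}$.

\end{document}
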